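# The topology of contact sets in the thin obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how complicated the contact set of a global solution to the thin obstacle problem can be. In $\mathbb R^3$, for analytic superharmonic obstacles, we prove that it has finitely many components and a piecewise analytic boundary, and that it changes topology only at a discrete set of heights of the obstacle.

In $\mathbb R^{n+1}$ with $n\ge3$, we construct global solutions with growth of order at most $m$ whose contact set is compact and has at least $m^{c\log m}$ components. Hence contact sets obey no polynomial bound of the kind that holds for algebraic sets.

## 1. Introduction

In two dimensions, obstacle problems with analytic data have contact sets of finite topology. For the thin obstacle problem this goes back to Lewy [Lew72], who showed that the contact set consists of finitely many intervals. For the classical obstacle problem, Sakai [Sak91, Sak93] showed that singularities are isolated points, cusps, or analytic curves. Both results rely on one complex variable, and both fail for $C^\infty$ data [Sch77, FR21].

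In higher dimensions, the literature describes the size of the free boundary and the manifolds that cover its singular part [GP09, BFR18, FS18, FJ21, SY23]. These results do not prevent infinitely many components from accumulating at one point.

We consider the *thin obstacle problem* in $\mathbb R^{n+1}$:
$$
\left\{
\begin{array}{ll}
u\ge0 &\text{on }\{x_{n+1}=0\},\\
\Delta u=0 &\text{outside }\Lambda(u):=\{x_{n+1}=0,\ u=0\},\\
\Delta u\le 0,\quad u\text{ even in }x_{n+1}.
\end{array}\right.\tag{1.1}
$$
Here $\Lambda(u)$ is the *contact set*, and its boundary $\Gamma(u)$ in $\mathbb R^n$ is the *free boundary*.

Let $n\ge2$, and let $\varphi\in C(\mathbb R^n)$ have $\{\varphi>0\}$ bounded. We write $v[\varphi]$ for the least nonnegative superharmonic function in $\mathbb R^{n+1}$ that lies above $\varphi$ on the thin space. If $\varphi$ is a polynomial, subtracting its even harmonic extension from $v[\varphi]$ gives a global solution of (1.1), with polynomial growth and compact contact set. Eberle, Ros-Oton and Weiss [ERW] showed that all such solutions arise in this way.

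For quadratic growth these contact sets are ellipsoids [EY]; for the cubic counterpart with bounded positivity set, see [Kit26]. Fernández-Real and Yu [FY25] proved that, as the growth increases, they approximate every compact set.

That theorem raises two questions. Can an analytic obstacle produce a wild contact set exactly, and not only approximately? And how much topology can a solution of given growth have? We address both.

### 1.1. Finite topology in three dimensions

Our first result extends Lewy's theorem to $\mathbb R^3$, for the superharmonic obstacles considered by Barrios, Figalli and Ros-Oton [BFR18].

**Theorem 1.1.** *Let $\varphi$ be real analytic in $\mathbb R^2$. Assume that $\{\varphi>0\}$ is bounded and nonempty, and that $\Delta\varphi\le0$ there. For $0\le t<\max\varphi$, let $\Lambda_t$ be the contact set of $v[\varphi-t]$. Then:*

1. *Every $\Lambda_t$ has finitely many components. Its boundary is a finite union of analytic Jordan curves, analytic open arcs, and points. At each of these points, $\Lambda_t$ is an isolated point, a cusp, or a double cusp.*
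2. *For every $T<\max\varphi$, only finitely many $t\in[0,T]$ have a singular free boundary point. Between two consecutive such values, the topology of $\Lambda_t$ is constant.*

Part (2) improves "almost every $t$" in the generic regularity results [FT23, CC24] to "all but a discrete set of $t$" in this setting. For comparison, the singular times of the planar Hele-Shaw flow are shown to be countable in [FZ21].

The theorem rests on a local classification. It needs no sign condition, so it applies at frequency 2 for any analytic obstacle.

**Theorem 1.2.** *Let $u$ solve (1.1) in $B_1\subset\mathbb R^3$, and let $0$ be a free boundary point of frequency $2$. After a rotation, $\Lambda(u)$ coincides near $0$ with one of the following sets:*

- *(a) the point $\{0\}$;*
- *(b) an analytic curve, near which $u$ is harmonic;*
- *(c) a cusp $\{0\}\cup\{x_1>0,\ g_-(x_1)\le x_2\le g_+(x_1)\}$;*
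- *(d) a double cusp $\{0\}\cup\{x_1\neq0,\ g_-(x_1)\le x_2\le g_+(x_1)\}$.*

*In (c) and (d), all other nearby free boundary points are regular, $g_\pm$ are analytic away from $0$, and $g_\pm,g_\pm'\to0$ at $0$. Moreover, $g_+-g_-=|x_1|^{k/2+o(1)}$ for an integer $k\ge2$, which is odd in (c) and even in (d).*

A related result for the classical obstacle problem is [ESW22], which describes cross-sections of the contact set near singular points.

**Remark.** The class in Theorem 1.1 contains the nonconvex examples of [FY25, Lemmas 1.2, 5.1, 5.2], and it is flexible. Indeed, for $\varphi=1-M\prod_j|x-z_j|^2$ the contact set contains the points $z_j$, and it shrinks to them as $M\to\infty$.

Without the sign condition, points of higher frequency occur (see, for instance, [Fer26]). We do not prove finiteness near such points, nor in higher dimensions.

### 1.2. Superpolynomially many components

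When $n=1$, the square of the complex derivative of a global solution with growth $m$ is a polynomial, so there are at most $m$ contact components. Linear bounds also hold for algebraic droplets in the plane [LM16]. A sublevel set of a polynomial of degree $m$ in $\mathbb R^n$ has $O(m^n)$ components [Mil64]. Nothing of this kind survives for the thin obstacle problem in higher dimensions.

**Theorem 1.3.** *Let $n\ge3$. There is $c>0$ such that, for every large $m$, some global solution of (1.1) with growth of order at most $m$ has a compact contact set with at least $m^{c\log m}$ connected components.*

The proof arranges small contact regions in about $\log m$ concentric rings. Each ring responds nonlinearly to the oscillating field of the previous one, and multiplies its frequency. The bound has the same form as Carstensen's for parametric shortest paths [Car83], although the construction is different.

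### 1.3. Structure of the paper

Section 2 collects known facts. In Section 3 we encode a solution near a singular point in a family of holomorphic functions of one variable. Sections 4 and 5 treat the cases where these vanish to infinite and to finite order, and prove Theorem 1.2. Theorems 1.1 and 1.3 are proved in Sections 6 and 7.

## 2. Preliminaries

### 2.1. Notation

We identify the thin space with $\mathbb R^n$, and write $B'_r$ for its balls. In $\mathbb R^3$ we set $G(x)=1/(4\pi|x|)$ and $Q_r=(-r,r)^3$. For a solution $u$ we write $\mu=-\Delta u\ge0$. The $j$-th Taylor coefficient of $F$ at $0$ is $[F]_j$.

### 2.2. Regular and singular points

Solutions are $C^{1,1/2}$ on each side of the thin space, with interior estimates [AC04]. Almgren's frequency at a free boundary point is either $3/2$ or at least $2$, and it is upper semicontinuous in the point and in the solution [ACS08]. Points of frequency $3/2$ are called *regular*. We use two more facts.

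**(R)** Near a regular point the free boundary is analytic [KPS15]. Suppose that $u_j\to u$ locally uniformly, that $x_0$ is regular for $u$, and that $\eta>0$. Then, in some neighborhood of $x_0$ and for large $j$, the set $\Gamma(u_j)$ consists of regular points. It is an $\eta$-Lipschitz graph over the tangent to $\Gamma(u)$ at $x_0$, has $\Lambda(u_j)$ on one side, and converges uniformly to $\Gamma(u)$. See [ACS08] and [PSU12, Chapter 9].

**(S)** Let $n=2$, and let $0$ have frequency $2$. Then $u=p+o(|x|^2)$, where $p\neq0$ is a harmonic quadratic form, even in $x_3$ and nonnegative on the thin space. For every form $q$ with these properties, $r^{-6}\int_{\partial B_r}(u-q)^2$ is nondecreasing in $r$. See [GP09].

### 2.3. Comparison principle

If $u_1,u_2$ solve the problem with the same obstacle, then $|u_1-u_2|$ is subharmonic. The function $v[\varphi]$ vanishes at infinity, is harmonic off its contact set, and satisfies
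$$\|v[\varphi]-v[\psi]\|_\infty\le\|\varphi_+-\psi_+\|_\infty.\tag{2.1}$$
An analytic obstacle is reduced locally to (1.1) by subtracting its even harmonic extension.

## 3. Reduction to one variable

In Sections 3–5, $n=2$ and $p(x)=x_2^2-x_3^2$. We assume that $u$ solves (1.1) and that
$$|u-p|\le\varepsilon|x|^2\quad\text{in }B_2,\tag{3.1}$$
with $\varepsilon$ small. This condition is preserved by the rescalings $r^{-2}u(r\,\cdot)$, $r\le1$. It implies that $|x_2|\le2\sqrt\varepsilon|x_1|$ on $\Lambda(u)$.

For $r\le1$, let $\mu_r$ be the restriction of $\mu$ to $Q_r$, and set
$$h_r:=u-G*\mu_r .$$
This function is harmonic in $Q_r$. Since $\Delta p=0$, we have $\mu(Q_r)\le C\varepsilon r^3$. By the gradient estimate, $\mu_r$ has density at most $Cr$ on the thin plane. A planar measure $\nu$ with density at most $D$ satisfies
$$G*\nu\le C\big(D\,\nu(\mathbb R^3)\big)^{1/2},\tag{3.2}$$
so $|h_r-p|\le C\sqrt\varepsilon r^2$ in $Q_r$.

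Therefore $h_r(\zeta,\xi):=h_r(\zeta,\xi,0)$ extends holomorphically to $\{|\zeta|,|\xi|\le r/3\}$, where it differs from $\xi^2$ by at most $C\sqrt\varepsilon r^2$. For $|\zeta|\le r/5$, the function $h_r(\zeta,\cdot)$ has a unique critical point $\gamma_r(\zeta)$ in $\{|\xi|\le r/4\}$. We define
$$F_r(\zeta):=h_r(\zeta,\gamma_r(\zeta)).$$
Both $\gamma_r$ and $F_r$ are holomorphic and real on the real axis, and
$$|\gamma_r|+r|\gamma_r'|+r^2|\gamma_r''|\le C\sqrt\varepsilon r,\qquad |F_r|\le C\sqrt\varepsilon r^2 .$$
For real $|x_1|,|x_2|\le r/5$ we have
$$\tfrac12(x_2-\gamma_r(x_1))^2\le h_r(x_1,x_2)-F_r(x_1)\le2(x_2-\gamma_r(x_1))^2.\tag{3.3}$$

We will use the following remark about critical values. Let $h,\tilde h$ be close to $\xi^2$ on the polydisc of radius $r/4$. Along the segment from $h$ to $\tilde h$, the derivative of the critical value is $\tilde h-h$ evaluated at the critical point. So the two critical values differ by at most $\sup|\tilde h-h|$. Up to a quadratic error, their difference is $\tilde h-h$ at either critical point.

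Set $r_i=10^{-i}$ and $g_i(\zeta)=F_{r_i}(r_i\zeta/5)$. Let $E_i=\|g_i\|$ be the norm in the Hardy space $H^2$ of the unit disc. Then $E_i\le C\sqrt\varepsilon r_i^2$, and $|F_{r_i}|\le2E_i$ on $\{|\zeta|\le r_i/10\}$. Put $\ell_i=\log(r_i^2/E_i)$.

**Lemma 3.1.** *For $x\in\Lambda(u)\cap Q_1\setminus\{0\}$, let $K_x(\zeta):=G\big((\zeta,\gamma_{|x_1|}(\zeta),0)-x\big)$, with $G$ continued holomorphically. Then:*

1. *$F_{r'}(\zeta)-F_r(\zeta)=\int_{Q_r\setminus Q_{r'}}K_x(\zeta)\,d\mu(x)$ for $r'<r$ and $|\zeta|\le r'/5$.*
2. *$\mu(Q_{r_{i+1}})\le Cr_iE_i/\ell_i$.*
3. *$\|g_{i+1}-g_i(\cdot/10)\|\le CE_{i-1}/\ell_{i-1}$ for $i\ge1$.*

*Proof.* (1) Let $r'\le s<s'\le r$. Since $\mu$ has bounded density, $h_s-h_{s'}=G*(\mu_{s'}-\mu_s)$ is $O(s'-s)$ on the polydisc of radius $s/4$. By the remark above,
$$F_s-F_{s'}=\int_{Q_{s'}\setminus Q_s}K_x\,d\mu+O\big((s'-s)^2\big).$$
We sum over finer and finer partitions of $[r',r]$.

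(2) Let $r=r_i$ and $\nu=\mu_{r_{i+1}}$. On the support of $\nu$ we have $u=0$, so (3.3) gives
$$0\le G*\nu\le G*\mu_r=-h_r\le2E_i-\tfrac12(x_2-\gamma_r(x_1))^2.$$
Thus the support lies within distance $2\sqrt{E_i}$ of the graph of $\gamma_r$. By the maximum principle, $G*\nu\le2E_i$ everywhere.

Let $\lambda$ be the length measure on that graph over $|x_1|\le r/5$. Then $G*\lambda\ge c\ell_i$ on the support of $\nu$, and
$$c\ell_i\,\nu(\mathbb R^3)\le\int G*\lambda\,d\nu=\int G*\nu\,d\lambda\le CrE_i .$$

(3) This follows from (1), (2), and the bound $|K_x|\le C/|x_1|$. ∎

The next lemma is a version, with delay, of the Poincaré–Perron theorem on difference equations (compare [Cof64]). Let $\Pi_k$ denote truncation of a power series at degree $k$.

**Lemma 3.2.** *Let $g_i\in H^2$ satisfy $\|g_{i+1}-g_i(\cdot/10)\|\le\delta_i\|g_{i-1}\|$. For $k\ge0$, set*
$$P_i=\|\Pi_kg_i\|,\qquad R_i=\|g_i-\Pi_kg_i\|+10^{-k-1}\|g_{i-1}\|.$$

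1. *Given $k$ and $L\ge1$, there is $\delta>0$ with the following property. If $R_{i_0}<LP_{i_0}$ and $\delta_i\le\delta$ for $i\ge i_0$, then $R_i<LP_i$ and $P_{i+1}\ge\frac12 10^{-k}P_i$ for all $i\ge i_0$.*
2. *If $\delta_i\to0$, then either $\|g_i\|=O(10^{-Ni})$ for every $N$, or there are $k$ and $b_i\ne0$ with $g_i/b_i\to\zeta^k$ and $b_{i+1}/b_i\to10^{-k}$.*

*Proof.* With $\eta=10^{-k-1}$, we have
$$P_{i+1}\ge10\eta P_i-\frac{\delta_i}\eta R_i,\qquad R_{i+1}\le\Big(2\eta+\frac{\delta_i}\eta\Big)R_i+\eta P_i .$$
If $R_i<LP_i$ and $\delta_i$ is small, these give $P_{i+1}\ge5\eta P_i$ and $R_{i+1}/P_{i+1}\le0.6\,R_i/P_i+0.2<L$. This proves (1).

For (2), suppose first that $P_i=o(R_i)$ for every $k$. Then $R_{i+1}\le3\eta R_i$ for large $i$ and every $k$, which is the first alternative.

Otherwise, take the least $k$ for which this fails. By (1), $R_i\le CP_i$ for large $i$. So $\|g_{i-1}\|\le C\|g_i\|$, and the error in the recurrence is $o(P_i)$. It follows that $P_{i+1}\ge(10^{-k}-o(1))P_i$ and
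$$\|g_{i+1}-\Pi_kg_{i+1}\|\le10^{-k-1}\|g_i-\Pi_kg_i\|+o(P_i).$$
Hence $\|g_i-\Pi_kg_i\|=o(P_i)$. By the minimality of $k$, also $\|\Pi_{k-1}g_i\|=o(\|g_i\|)$. We take $b_i=[g_i]_k$. ∎

**Corollary 3.3.** *For every $\delta>0$, if $\varepsilon$ in (3.1) is small enough, then*
$$|F_{r_i}(0)|+r_i|F_{r_i}'(0)|\le\delta\,(E_i+E_{i-1})\qquad\text{for all }i\ge1.$$

*Proof.* We have $\ell_i\ge c|\log\varepsilon|$ for all $i$. If the estimate failed, Lemmas 3.1(3) and 3.2(1) with $k=1$ would give $E_j\ge c\,20^{-j}$ for all large $j$. This contradicts $E_j\le100^{-j}$. ∎

If $u=p+o(|x|^2)$, then $E_i=o(r_i^2)$ and $\ell_i\to\infty$, so Lemma 3.2(2) applies. Either $E_i=O(r_i^N)$ for every $N$ (*infinite order*), or there are $k\ge2$ and real $\alpha_i\neq0$ such that
$$F_{r_i}(\zeta)=\alpha_i(\zeta/r_i)^k+o(|\alpha_i|)\ \text{ on }\{|\zeta|\le r_i/10\},\qquad \alpha_{i+1}/\alpha_i\to10^{-k}\tag{3.4}$$
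(*finite order*). In the second case $E_i\simeq|\alpha_i|$.

## 4. Points of infinite order

**Proposition 4.1.** *At a point of infinite order, $u$ is harmonic near $0$, and $\Lambda(u)$ is an analytic curve near $0$.*

The idea is that of Pringsheim's theorem on power series with positive coefficients. Since $\mu\ge0$, its contributions to a high Taylor coefficient of $F_r$ cannot cancel. The difficulty is to continue $\gamma_s$ almost up to the points $\pm s$.

Let $M(s)=\mu(Q_{\min\{s,1\}})$. By Lemma 3.1(2), $M(s)=O(s^N)$ for every $N$. After rescaling by a power of $10$, we may assume that $M(s)\le\varepsilon(s/2)^{16}$ for all $s$. Let $\omega(R)$ be the least $\omega\ge0$ such that
$$M(s+t)\le\varepsilon(\omega s+t)^8\qquad\text{for all }0<s\le R,\ t\ge0 .$$
Then $\omega$ is nondecreasing, and $\omega(R)\le R$.

**Lemma 4.2.** *Let $s\le\sqrt\varepsilon$, and let $j\ge100$ be even, with $\omega(s)\le1/j$. Then*
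$$|[F_s]_j|\le Cs^{-j},\qquad\text{and}\qquad [K_x]_j\ge\frac{s^{-j-1}}{8\pi}\quad\text{for }x\in\Lambda(u),\ |x_1|=s.$$

*Proof.* Put $\tau=s/j$, so that
$$M(s+t)\le\varepsilon(\tau+t)^8\qquad\text{for }t\ge0.\tag{4.1}$$
Let $Y_s=\Lambda(u)\cap\overline{Q_1}\setminus Q_s$, and define
$$\Omega=\{|\zeta|<2s,\ |\operatorname{Re}\zeta|<s-\tfrac\tau2+|\operatorname{Im}\zeta|\},$$
$$\mathcal U=\{(\zeta,\xi):\ \zeta\in\Omega,\ |\xi|<s,\ |\xi-y_2|<\tfrac12|\zeta-y_1|\ \text{ for all }y\in Y_s\}.$$
The set $\Omega$ is star-shaped, and $\mathcal U$ is open with convex fibers. For $\zeta\in\Omega$ and $y\in Y_s$,
$$|\zeta-y_1|\ge c(\tau+|y_1|-s).\tag{4.2}$$

**Step 1.** We continue $h_s=h_1+G*(\mu_1-\mu_s)$ to $\mathcal U$. For $Z=(\zeta,\xi,0)$ and $y\in Y_s$, use the formula
$$G(Z-y)=\frac{\operatorname{sgn}y_1}{4\pi(y_1-\zeta)}\Big(1+\frac{(\xi-y_2)^2}{(\zeta-y_1)^2}\Big)^{-1/2}.\tag{4.3}$$
Its derivatives of order $l$ are $O(|\zeta-y_1|^{-1-l})$. By (4.1) and (4.2),
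$$\int_{Y_s}|\zeta-y_1|^{-3}d\mu\le C\int_0^\infty(\tau+t)^{-4}M(s+t)\,dt\le C\varepsilon .$$
So $h_s$ is holomorphic in $\mathcal U$, with $|h_s|\le1$ and $|D^2h_s-D^2p|\le C\sqrt\varepsilon$. In particular, $h_s(\zeta,\cdot)$ has at most one critical point in each fiber.

**Step 2.** We claim that if $(\zeta,\xi)\in\mathcal U$ and $\partial_\xi h_s(\zeta,\xi)=0$, then
$$|\xi-x_2|\le C\sqrt\varepsilon\,|\zeta-x_1|\qquad\text{for all }x\in Y_s\text{ with }|x_1|\le4s.\tag{4.4}$$
Let $t=|Z-x|$. Then $c(\tau+|x_1|-s)\le t\le\frac32|\zeta-x_1|\le9s$. Put $s'=|x_1|+4t$. By (4.1), $M(s'+t')\le\varepsilon(Ct+t')^8$ for $t'\ge0$.

Each $y\in Y_{s'}$ satisfies $|y-x|\ge4t+|y_1|-s'$. As in Step 1, $h_{s'}$ is therefore holomorphic in the complex ball of radius $t$ about $x$, and $|D^2h_{s'}-D^2p|\le C\sqrt\varepsilon$ there. For $y\in Y_{s'}$, this continuation of $G(Z-y)$ agrees with (4.3), because both square roots have positive real part.

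By (3.2), $0\le u-h_{s'}\le Ct^4$. Hence $h_{s'}(x)\le0$ and $h_{s'}(x\pm t^2e_2)\ge-Ct^4$, which gives $|\partial_2h_{s'}(x)|\le Ct^2$. Consequently,
$$|\partial_2h_{s'}(Z)-2(\xi-x_2)|\le C\sqrt\varepsilon\,t+Ct^2 .$$
Finally, by (4.1)–(4.3),
$$|\partial_2(h_s-h_{s'})(Z)|\le C\int_{Q_{s'}\setminus Q_s}(\tau+|y_1|-s)^{-2}d\mu\le Ct^6 .$$
Since $t\le9\sqrt\varepsilon$, (4.4) follows.

**Step 3.** We continue $\gamma_s$ along the rays of $\Omega$, starting from $(0,\gamma_s(0))\in\mathcal U$. As long as the graph stays in $\mathcal U$, Step 1 gives $|\gamma_s'|\le C\sqrt\varepsilon$, and so $|\gamma_s|\le C\sqrt\varepsilon s$. Then (4.4) also holds for $|x_1|\ge4s$, because $|x_2|\le2\sqrt\varepsilon|x_1|$.

The graph therefore never reaches the boundary of a fiber. Thus $\gamma_s$ and $F_s$ extend holomorphically to $\Omega$, with $|F_s|\le1$. For $x\in\Lambda(u)$ with $x_1=\pm s$, (4.3) and (4.4) give
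$$K_x(\zeta)=\frac{1+b(\zeta)}{4\pi(s\mp\zeta)},\qquad |b|\le C\varepsilon\ \text{ in }\Omega .$$

We apply Cauchy's formula on the boundary of $\{|\zeta|\le\frac32s,\ |\operatorname{Re}\zeta|\le s-\tau+|\operatorname{Im}\zeta|\}$, a contour of the type used in [FO90]. On it,
$$|s\mp\zeta|\ge\tau/\sqrt2,\qquad \oint|\zeta|^{-j-1}|d\zeta|\le Cs^{-j}/j .$$
This gives the bound on $[F_s]_j$. Since $j$ is even, it also gives $|4\pi[K_x]_j-s^{-j-1}|\le C\varepsilon s^{-j-1}$. ∎

*Proof of Proposition 4.1.* Suppose that $\omega(R)\le\omega\le R$, where $R$ is small and $\omega>0$. Choose an even $j\in[\frac1{2\omega},\frac1\omega]$.

By Lemma 3.1(1),
$$[F_{r_i}]_j-[F_R]_j=\int_{Q_R\setminus Q_{r_i}}[K_x]_j\,d\mu .$$
The order is infinite, so $[F_{r_i}]_j\to0$. Lemma 4.2 then gives $\int_{Q_R}|x_1|^{-j-1}d\mu\le CR^{-j}$, and hence
$$M(s)\le C(s/R)^j\qquad\text{for }s\le R.\tag{4.5}$$

We deduce that
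$$\omega\big((1-\sqrt\omega)R\big)\le\omega/2 .\tag{4.6}$$
Indeed, let $s\le(1-\sqrt\omega)R$ and $t\ge0$. If $s+t\ge(1-\frac12\sqrt\omega)R$, the definition of $\omega(R)$ gives
$$(M(s+t)/\varepsilon)^{1/8}\le\omega R+(s+t-R)_+\le t .$$
Otherwise, (4.5) and $1/R\le1/\omega$ give
$$(M(s+t)/\varepsilon)^{1/8}\le\frac{C_\varepsilon}{\omega}e^{-c/\sqrt\omega}(s+t)\le\frac\omega2s+t .$$

We iterate (4.6), starting from $\omega=R$. Since $\prod_i(1-\sqrt{2^{-i}R})>0$, the function $\omega(\cdot)$ vanishes at a positive radius. So $\mu=0$ near $0$.

For small $r$ we then have $h_r=u$, and the germ $F_r$ does not depend on $r$. It vanishes to infinite order, so it is zero. By (3.3), $\Lambda(u)$ is the graph of $\gamma_r$ near $0$. ∎

## 5. Points of finite order

Assume (3.4). Given a small real $z\neq0$, choose $i$ with $r_i/200\le|z|<r_i/20$. Write $r,F,\gamma,E$ for $r_i,F_{r_i},\gamma_{r_i},E_i$. Constants may now depend on $k$.

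If $\alpha_iz^k>0$, then $u\ge h_r\ge F(z)>0$ on $\{x_1=z\}$ near the axis, so this slice has no contact. In the opposite case, the contact set is asymptotically a strip.

Let $U_0$ be the explicit solution
$$U_0(X)=\operatorname{Re}\Big(w\sqrt{w^2-1}-\log\big(w+\sqrt{w^2-1}\big)\Big),\qquad w=X_2+i|X_3|.$$
Its contact set is $\{|X_2|\le1\}$, its free boundary is regular, and $\partial_3^+U_0<0$ for $|X_2|<1$. Moreover, $U_0=p-\log(1+|w|)+O(1)$.

**Proposition 5.1.** *Suppose that $\alpha_iz^k<0$. Let $a\in(0,r/10)$ solve $a^2\log(r/a)=-F(z)$, and let $x_z=(z,\gamma(z),0)$. Then*
$$a^{-2}u(x_z+a\,\cdot)\to U_0\quad\text{locally uniformly, as }z\to0.$$
*All contact points of $Q_r$ with $x_1=z$ lie within distance $Ca$ of $x_z$.*

*Proof.* Let $\ell=\log(r/a)$ and $I=\{|s-z|\le|z|/2\}$. On $I$ we have $-F\simeq E\simeq a^2\ell$ and $|F'|\le CE/r$. Also $\ell\simeq\ell_{i-1}\to\infty$, so Lemma 3.1(2) gives $\mu(Q_r)\le Cra^2$. Let $d(x)=|(x_2-\gamma(x_1),x_3)|$.

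**Step 1.** Consider the barrier
$$V(x)=\frac1{4a\ell}\int_I\int_{-a}^a\frac{-F(s)\sqrt{1+\gamma'(s)^2}}{|x-(s,\gamma(s)+\eta,0)|}\,d\eta\,ds .$$
Let $x_1\in I$ and $d\le r$, and put $d_\eta=|(x_2-\gamma(x_1)-\eta,x_3)|$. The denominator is comparable to $|s-x_1|+d_\eta$. For $|s-x_1|\ge d_\eta$, the integrand equals
$$\frac{-F(x_1)}{|s-x_1|}+O\Big(\frac Er+\frac{E\,d_\eta}{|s-x_1|^2}\Big).$$
The average of $\log d_\eta$ over $|\eta|\le a$ is $\log(a+d)+O(1)$. Therefore
$$V=-F(x_1)+\frac{F(x_1)}\ell\log\Big(1+\frac da\Big)+O(a^2)\qquad\text{if }|x_1-z|\le|z|/4,\tag{5.1}$$
and the corresponding upper bound holds for all $x_1\in I$.

**Step 2.** Let $W=G*\mu_r=u-h_r$. On the strip that carries the charge of $V$, (3.3) gives
$$W\ge-F-2a^2\ge V-Ca^2 .$$
By the maximum principle, $W\ge V-Ca^2$ everywhere.

Conversely, let $W_1$ be the potential of the part of $\mu_r$ in $\{|x_1-z|\le|z|/4\}$. On the support of that part, (3.3) and (5.1) give
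$$W_1\le-h_r\le-F-\tfrac12d^2\le V+Ca^2 .$$
So $W_1\le V+Ca^2$ everywhere. For $|x_1-z|\le|z|/8$, we also have $W-W_1\le C\mu(Q_r)/r\le Ca^2$. In that region, and for $d\le r/10$, we obtain
$$u=(h_r-F(x_1))+\frac{F(x_1)}\ell\log\Big(1+\frac da\Big)+O(a^2).\tag{5.2}$$
Together with (3.3), this shows that $d\le Ca$ at contact points.

**Step 3.** The function $h_r-F(x_1)$ vanishes together with its gradient at $x_z$, and its Hessian nearby is $D^2p+o(1)$. By (5.2), the rescalings are locally bounded, and every subsequential limit is a global solution $U$ with $U-U_0$ bounded.

Outside a cylinder around the $X_1$-axis, $U-U_0$ is harmonic. Its gradient therefore tends to zero as the distance to the axis grows. For each $b\in\mathbb R$, the bounded subharmonic function $|U(\cdot+be_1)-U|$ then has averages over large balls tending to zero, so it vanishes.

Hence $U$ does not depend on $X_1$. Now $|U-U_0|$ is bounded and subharmonic in the plane, so $U-U_0$ is constant. Both functions vanish on the support of $\Delta U_0=\Delta U$, so $U=U_0$. ∎

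*Proof of Theorem 1.2.* Let $p$ be the blow-up given by (S). If it is positive definite on the thin plane, we are in case (a). Otherwise we normalize it to $x_2^2-x_3^2$, and rescale so that (3.1) holds.

If the order is infinite, Proposition 4.1 gives (b). If it is finite, the sign of $\alpha_i$ is eventually constant. On a side of the origin where $\alpha_iz^k>0$, there is no contact.

On a side where $\alpha_iz^k<0$, we apply Proposition 5.1. Near $X_2=\pm1$, (R) shows that the rescaled free boundary consists of two regular graphs, with slopes tending to zero. Between them there is contact, because $\partial_3^+U_0<0$. Outside them there is none, because $U_0>0$ and $d\le Ca$ on the contact set.

Thus the contact set on that side is $\{g_-\le x_2\le g_+\}$, with $g_+-g_-=(2+o(1))a$. Since $E_i=r_i^{k+o(1)}$, we have $a=|z|^{k/2+o(1)}$. If $k$ is odd, exactly one side has contact, which is (c). If $k$ is even, we obtain (a) or (d). ∎

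## 6. Proof of Theorem 1.1

Write $v_t=v[\varphi-t]=G*\mu^t$ and $u_t=v_t-\varphi+t$, with $\varphi$ extended harmonically near the thin plane. For $t>t'$, the function $u_t-u_{t'}$ is nonnegative and bounded. It is harmonic and positive off the thin plane. In particular, $\Lambda_t\subset\Lambda_{t'}$. Fix $T<\max\varphi$.

**Step 1.** We recall the nondegeneracy from [BFR18, Lemma 3.1]. For $t\le T$, the sets $\Lambda_t$ stay in a compact subset of $\{\varphi>0\}$, since $v_t\ge v_T>0$. On $\{\varphi>0\}\setminus\Lambda_t$, the Laplacian in the thin variables satisfies
$$\Delta'u_t\ge-\partial_{33}v_t=\frac1{4\pi}\int\frac{d\mu^t(y)}{|x-y|^3}\ge c>0 .$$
By the maximum principle, $\sup_{B'_r(x)}u_t\ge cr^2$ at all free boundary points, uniformly for small $r$ and $t\le T$.

So every free boundary point is regular or has frequency $2$. Moreover, limits of free boundary points as $t$ varies are free boundary points, and limits of singular points are singular.

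**Step 2.** Fix $t$, and apply Theorem 1.2 at each singular point. Points of types (a), (c) and (d) are isolated in the compact singular set. Points of type (b) form a relatively open subset of it. So the former are finite in number, and the latter form finitely many analytic Jordan curves.

After removing the former points, the free boundary is an analytic one-dimensional manifold. Each free boundary point has a neighborhood meeting at most four of its components. By compactness, there are finitely many components. The compact set $\Lambda_t$ is locally connected, so it also has finitely many components. This proves (1).

**Step 3.** Suppose, for a contradiction, that $x^j$ is a singular point of $u^j:=u_{t_j}$, where $t_j\to t_0$ and $t_j\ne t_0$. We may assume that $x^j\to0$. By Step 1, the origin is singular for $u:=u_{t_0}$. Let $p$ be its blow-up.

By the monotonicity in (S) and the subharmonicity of $|u^j(x^j+\cdot)-p|$, for each $\varepsilon>0$ there is $\rho>0$ such that
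$$|u^j(x^j+x)-p(x)|\le\varepsilon|x|^2\qquad\text{for }|x|\le\rho\text{ and all large }j.\tag{6.1}$$
Let $w=|u^j-u|$. We have $x^j\ne0$, since otherwise $w=O(|x|^2)$, against Hopf's lemma.

The contact sets are nested. So either $x^j\in\Lambda(u)$ or $0\in\Lambda(u^j)$, and in both cases (6.1) gives $p(x^j)=o(|x^j|^2)$. Hence $p$ is degenerate. After normalization, $p=x_2^2-x_3^2$ and $x^j_2=o(|x^j|)$.

Let $r=r(j)$ be the power of $10$ with $r/10<|x^j|\le r$, and let $\beta=w(re_3)>0$. We claim that
$$w(r\,\cdot)/\beta\to1\quad\text{in }L^1_{\rm loc}(\mathbb R^3).\tag{6.2}$$
These functions are bounded in $L^1_{\rm loc}$, by the Poisson formula in the half-space. They are subharmonic, hence locally bounded. They are harmonic outside sets that shrink to the $x_1$-axis, which is removable for bounded harmonic functions. Any limit is thus an entire nonnegative harmonic function, equal to $1$ at $e_3$. This proves (6.2).

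Let $h_s,F_s,\mu$ be the objects of Section 3 for $u$. Let $h^j_s,F^j_s,\mu^j$ be those for $u^j$, with cubes centered at $x^j$. By (3.4) and Lemma 3.1(2), there is $\alpha=\alpha(j)$ such that
$$F_{100r}(\zeta)=\alpha(\zeta/r)^k+o(|\alpha|)\ \text{ for }|\zeta|\le10r,\qquad \mu(Q_{200r})=o(r|\alpha|).$$
At a point of infinite order, this holds with $\alpha=0$ and $k=2$, by Proposition 4.1.

Put $\mathcal E=|\alpha|+\beta$. Since $\mu^j=\mu\mp\Delta w$ and $\mu^j\ge0$, (6.2) gives $\mu^j(Q_{100r})=o(r\mathcal E)$. For $s\in\{r,10r\}$, the harmonic function $h^j_s-h_{100r}\mp\beta$ therefore has mean absolute value $o(\mathcal E)$ on $x^j+Q_s$. Its holomorphic extension is then $o(\mathcal E)$ on the polydisc of radius $s/4$. Comparing critical values, we find
$$F^j_s(\zeta)=\alpha\Big(\frac{\zeta+x^j_1}r\Big)^k\pm\beta+o(\mathcal E)\qquad\text{for }|\zeta|\le s/5 .$$

By (6.1), Corollary 3.3 applies to $u^j$ with $\delta\to0$. It gives
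$$\alpha\,(x^j_1/r)^k\pm\beta=o(\mathcal E),\qquad k\alpha\,(x^j_1/r)^{k-1}=o(\mathcal E).$$
As $|x^j_1|/r\ge1/20$, we get first $\alpha=o(\mathcal E)$ and then $\beta=o(\mathcal E)$. This is a contradiction.

**Step 4.** Only finitely many $t\in[0,T]$ have singular points, by Step 3. Let $t_0$ be any other value. By Step 1 and (R), for $t$ near $t_0$ the free boundary is a small Lipschitz graph over $\partial\Lambda_{t_0}$, with the contact set on the same side. So $\Lambda_t$ is isotopic to $\Lambda_{t_0}$. This proves (2). ∎

## 7. Proof of Theorem 1.3

We first build a periodic family of obstacles in $\mathbb R^2=\mathbb C$. During one period, a given contact region appears and disappears superpolynomially many times.

Let $N$ be large, $k=100^{2N}$, and $\sigma=k^{-3}$. The letter $P$ denotes positive quantities bounded by $k^C$, with $C$ depending only on $n$.

**Lemma 7.1.** *There are an integer $Q\ge100^{N^2}$, a number $A\in[4^{-k},1]$, and a closed disc $D\subset\mathbb R^2$ with center $x_*$ and radius $\sigma/2$. There are also obstacles $\varphi_\theta$, supported in $B'_1$, whose derivatives of order $j$ in $(y,\theta)$ are bounded by $4^kP^{j+1}j!^2$. The solutions $v_\theta=v[\varphi_\theta]$ in $\mathbb R^3$ satisfy:*

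1. *$v_\theta-\varphi_\theta\ge A/4$ on $\partial D$ for all $\theta$, and in all of $D$ if $\cos Q\theta=1$.*
2. *If $\cos Q\theta=-1$, then $v_\theta\le H+A\sigma^2/|\cdot-x_*|$ in $B_\sigma(x_*)$, where $H$ is harmonic and $H(x_*)\le\varphi_\theta(x_*)-A/4$.*

*Proof.* For $1\le i\le N+1$, set
$$k_i=100^{2N+1-i},\qquad\epsilon_i=2^{-k_i},\qquad\rho_i=4^{-i},\qquad\Theta_1=\theta,\qquad\Theta_{i+1}=k_{i+1}\Theta_i .$$
Then $\Theta_{N+1}=Q\theta$, where $Q=k_2\cdots k_{N+1}\ge100^{N^2}$. Since $k_i\ge\sqrt k$, every $P$ is $2^{o(k_i)}$ as $N\to\infty$.

For $i\le N$, let $X_i$ consist of the points $\rho_ie^{2\pi\mathrm il/q_i}$, $l\in\mathbb Z$, where $q_i=k_{i+1}(k_i-1)$. Let $X_{N+1}=\{x_*\}$, with $x_*=\rho_{N+1}$. All these points are at mutual distance at least $4\sigma$.

The building block is $v[a-\kappa|y|^2]$, for $a,\kappa>0$. By scaling, its contact set lies in the disc of radius $\varrho=\sqrt{a/\kappa}$, and it is bounded by $a\min\{1,\varrho/|y|\}$. For a universal $c_0>0$, it equals
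$$\frac{c_0a\varrho}{|y|}\big(1+O(\varrho/|y|)\big)\qquad\text{for }|y|\ge2\varrho.\tag{7.1}$$

**Step 1.** We compute the field of one ring. Let $g(\psi)=|1-\frac14e^{\mathrm i\psi}|^2=\frac{17}{16}-\frac12\cos\psi$. Write
$$g^{3/2}=\sum_a\beta_ae^{\mathrm ia\psi},\qquad|1-te^{\mathrm i\psi}|^{-1}=\sum_jb_j(t)e^{\mathrm ij\psi}.$$
Multiplying binomial series gives $|\beta_a|\le C4^{-|a|}$, and $\beta_a\ge ca^{-3}4^{-a}$ for $a\ge2$. In the same way, $t^j/(2j)\le b_j(t)\le2t^j$ for $j\ge1$ and $t\le1/3$.

Given $A_i>0$, define for $|y|\le\rho_i/3$
$$V_i(y)=c_0A_i\epsilon_i\sum_{x\in X_i}\frac{g(k_i\arg x-\Theta_i)^{3/2}}{|y-x|},\qquad S_i(y)=c_0A_i\epsilon_i\sum_{x\in X_i}\frac{\beta_0}{|y-x|}.$$
Note that $S_i$ does not depend on $\theta$. Summing over the ring, with $M_i=c_0A_i\epsilon_iq_i/\rho_i$, we get
$$V_i-S_i=M_i\sum_{\substack{a\ne0\\ j\equiv ak_i\ (\mathrm{mod}\ q_i)}}\beta_a\,b_j(|y|/\rho_i)\,e^{\mathrm i(j\arg y-a\Theta_i)} .$$

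Write $j=ak_i-lq_i$. Then $j-a=(a-lk_{i+1})(k_i-1)$. So either $|a|+|j|\ge k_i-1$, or $a=j=lk_{i+1}$. The terms with $a=j=\pm k_{i+1}$ add up to
$$T_i(y)=2M_i\beta_{k_{i+1}}b_{k_{i+1}}(|y|/\rho_i)\cos(k_{i+1}\arg y-\Theta_{i+1}).$$
This is the signal passed to the next ring. We set $A_1=1$ and $A_{i+1}=4M_i\beta_{k_{i+1}}b_{k_{i+1}}(1/4)$. Then
$$P^{-1}16^{-k_{i+1}}\le A_{i+1}/M_i\le C\,16^{-k_{i+1}} .$$

The terms with $|a|+|j|\ge k_i-1$ add up to $O(M_i\epsilon_i)$. Those with $a=j=lk_{i+1}$ and $|l|\ge2$ add up to $O(M_i144^{-k_{i+1}})$. Therefore
$$|V_i-S_i-T_i|\le PA_i\epsilon_i^2+PA_{i+1}\epsilon_{i+1}^3\qquad\text{for }|y|\le\rho_i/3,\tag{7.2}$$
$$|T_i|\le CM_i48^{-k_{i+1}}\le PA_{i+1}\epsilon_{i+1}^{3/2}\qquad\text{for }|y|\le\rho_{i+1}/3.\tag{7.3}$$
Moreover, $A_{i+1}\epsilon_{i+1}\ge A_i\epsilon_i2^{-6k_{i+1}}$. Hence $A_l\epsilon_l\ge A_i\epsilon_i^{1.1}$ for $l>i$, and for large $N$,
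$$\sum_{i<l}PA_i\epsilon_i^{3/2}\le A_l\epsilon_l .\tag{7.4}$$
In particular, $A:=A_{N+1}\in[4^{-k},1]$.

**Step 2.** We define the obstacle. Let $\kappa_l=A_l/\epsilon_l^2$. For $x\in X_l$, set
$$\varphi_x(y)=-\kappa_l|y-x|^2+\begin{cases}g(k_1\arg x-\theta)&\text{if }l=1,\\ \frac{17}{16}A_l+\sum_{i<l}S_i(y)&\text{if }2\le l\le N,\\ \sum_{i\le N}S_i(y)&\text{if }l=N+1.\end{cases}$$
Fix an even cutoff $\chi:\mathbb R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac14,\frac14]$, with $|\chi^{(j)}|\le C^{j+1}j!^2$. Let
$$\varphi^l=\sum_{i\le l}\sum_{x\in X_i}\chi\big(|y-x|^2/\sigma^2\big)\,\varphi_x,\qquad v^l=v[\varphi^l],\qquad v^0=0 .$$
The functions $v^l$ increase with $l$. We take $\varphi_\theta=\varphi^{N+1}$. It satisfies the required derivative bounds, since $\kappa_l\le4^k$. Only the first ring depends on $\theta$.

**Step 3.** We prove by induction on $l\le N$ that the contact set of $v^l$ lies within distance $2\epsilon_i$ of the rings $X_i$, $i\le l$, and that
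$$\Big|v^l-\sum_{i\le l}V_i\Big|\le\sum_{i\le l}PA_i\epsilon_i^2\qquad\text{on }\{|y|\le\rho_l/3\}.\tag{7.5}$$

Assume this for $l-1$, where $l\le N+1$, and let $x\in X_l$. Put
$$a_x=A_l\,g(k_l\arg x-\Theta_l)\ \text{ if }l\le N,\qquad a_{x_*}=-\tfrac12A\cos Q\theta .$$
For $l\ge2$, (7.2)–(7.5) give $v^{l-1}=\sum_{i<l}S_i+T_{l-1}+O(A_l\epsilon_l)$ on $B'_\sigma(x)$. On the same disc,
$$T_{l-1}(y)=\tfrac12A_l\cos(k_l\arg x-\Theta_l)+O(PA_l|y-x|).$$
Also, $PA_l|y-x|\le\epsilon_l\kappa_l|y-x|^2+P^2A_l\epsilon_l$. So there is $\eta=PA_l\epsilon_l$ such that
$$a_x-\eta-(1+\epsilon_l)\kappa_l|y-x|^2\le\varphi_x-v^{l-1}\le a_x+\eta-(1-\epsilon_l)\kappa_l|y-x|^2\tag{7.6}$$
on $B'_\sigma(x)$. This is immediate for $l=1$. By (7.4), the exponent in $P$ does not grow with $l$.

The upper bound in (7.6) shows that, for every $l'\ge l$, the contact set of $v^{l'}$ in $B_\sigma'(x)$ lies within $2\epsilon_l$ of $x$.

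Let $w_x^\pm=v\big[a_x\pm2\eta-(1\mp\epsilon_l)\kappa_l|\cdot-x|^2\big]$. Enlarging $\eta$, we may assume that $\sum_{x'\in X_l\setminus\{x\}}w_{x'}^-\le\eta$ on $B'_\sigma(x)$. By (7.6) and the minimality of $v^l$,
$$v^l\le v^{l-1}+\sum_{x\in X_l}w_x^+ .\tag{7.7}$$

For the opposite bound, let
$$Z=PA_l\epsilon_l\sum_{i<l}\sum_{x\in X_i}\min\{1,\,2\epsilon_i/|\cdot-x|\},$$
with $P$ so large that $Z\ge\sum_{x\in X_l}w_x^-$ on the contact set of $v^{l-1}$. Consider $v^{l-1}+\sum_{x\in X_l}w_x^--Z-v^l$. It is nonpositive on that contact set. By (7.6), it is also nonpositive on the contact sets of the $w_x^-$. It is subharmonic elsewhere and vanishes at infinity, so
$$v^l\ge v^{l-1}+\sum_{x\in X_l}w_x^--Z .$$
If $l\le N$, then on $\{|y|\le\rho_l/3\}$ we have $Z\le PA_l\epsilon_l^2$, and (7.1) gives $\sum_xw_x^\pm=V_l+O(PA_l\epsilon_l^2)$. This proves (7.5).

**Step 4.** Take $l=N+1$. Since $v_\theta\ge v^N$ and $\kappa_{N+1}\sigma^2\gg A$, (7.6) gives (1). For (2), take $H=v^N$. Then (7.6) bounds $H(x_*)$, and (7.7) applies with $w_{x_*}^+\le CA\epsilon_{N+1}/|\cdot-x_*|$. ∎

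It remains to turn $\theta$ into a slow space variable, and to replace the obstacle by a polynomial.

*Proof of Theorem 1.3.* Write points of $\mathbb R^n$ as $(y,z)\in\mathbb R^2\times\mathbb R^{n-2}$, and set
$$\Psi(y,z)=\varphi_{2\pi|z|^2}(y)\,\chi(|z|^2/16).$$
This function is supported in $B_5'$, and its derivatives of order $j$ are bounded by $4^kP^{j+1}j!^2$. For any function $f$, we write $f_R(y,z)=f(y,z/R)$.

**Step 1.** Regard $\Psi$ as periodic, with period $50$ in each variable. Its Fourier coefficients are bounded by $4^kP\exp(-|\xi|^{1/2}/P)$. Truncate the series at frequency $k^C$, and replace each exponential by a Taylor polynomial. This gives a polynomial $f_0$ of degree at most $P$, with $|f_0-\Psi|\le8^{-k}$ on $B_{20}'$.

By Chebyshev's inequality, $|f_0(X)|\le(|X|/10)^{\deg f_0}\sup_{B'_{20}}|f_0|$ for $|X|\ge20$. Let $f=f_0-(|X|/10)^{2m'}$, where $m'\le P$ is large enough. Then $f<0$ outside $B_{20}'$, and
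$$|f-\Psi|\le A/100\ \text{ in }B_5',\qquad|f_+-\Psi_+|\le A/100\ \text{ in }\mathbb R^n .$$
By (2.1), $|v[f_R]-v[\Psi_R]|\le A/100$ for every $R$.

**Step 2.** As $R\to\infty$, we claim that
$$v[\Psi_R](y,Rz_0+z,x_{n+1})\to v_{2\pi|z_0|^2}(y,x_{n+1})$$
locally uniformly, and uniformly for $|z_0|\le1$.

By comparison, $0\le v[\Psi_R]\le C_N\min\{1,|(y,x_{n+1})|^{-1}\}$. Any subsequential limit solves the problem with the limiting obstacle, which is independent of $z$. The absolute difference between this limit and the claimed one is subharmonic. Its averages over large balls tend to zero, so it vanishes.

**Step 3.** Fix $R$ large, and let $\Lambda$ be the contact set of $v[f_R]$. By Lemma 7.1(1), $\Lambda$ does not meet $\partial D\times\{|z|\le R\}$. Nor does it meet $D\times\{|z|^2=R^2j/Q\}$ for $j=0,\dots,Q$.

Now let $|z_0|^2=(j+\frac12)/Q$, with $0\le j<Q$. Consider the ball of radius $\sigma/2$ about $(x_*,Rz_0,0)$ in $\mathbb R^{n+1}$. By Lemma 7.1(2), the mean of $v[f_R]$ over this ball is at most $f_R(x_*,Rz_0)-A/8$. Its value at the center is at least $f_R(x_*,Rz_0)$. So $v[f_R]$ is not harmonic there, and the ball meets $\Lambda$.

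Each of the $Q$ regions $D\times\{j/Q<|z/R|^2<(j+1)/Q\}$ thus contains a component of $\Lambda$.

The polynomial $f_R$ has degree at most $k^C=100^{2CN}$. Subtracting its even harmonic extension from $v[f_R]$ gives a global solution of (1.1), whose contact set is the compact set $\Lambda$. Given $m$, choose the largest $N$ with $100^{2CN}\le m$. Then $Q\ge100^{N^2}\ge m^{c\log m}$. ∎
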